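\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\Z}{\mathbb Z}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\ew}{\mathsf w}
\newcommand{\en}{\mathsf n}
\newcommand{\ee}{\mathsf e}
\newcommand{\es}{\mathsf s}

\begin{document}

\title{Exact sampling of the antiferroelectric 6-vertex model with domain wall boundary conditions in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An algorithm is constructed which produces a random state of the $N\times N$ 6-vertex model with domain wall boundary conditions for all weights with $\Delta\le -1$. The output has exactly the Gibbs distribution, and the expected running time is polynomial. For fixed weights with $\Delta<-1$ it takes $O(N^3)$ arithmetic operations, as many as domino shuffling takes at $\Delta=0$. The algorithm draws a pair of Gelfand--Tsetlin patterns and converts it into a state by a deterministic sequence of local moves.
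\end{abstract}

\section*{Introduction}

The phases of the 6-vertex model with weights $a,b,c>0$ are distinguished by the value of $\Delta=(a^2+b^2-c^2)/2ab$, see \cite{Bax}. This paper is about the antiferroelectric phase $\Delta<-1$ and its boundary, that is, about the weights with $c\ge a+b$.

Domain wall (DW) boundary conditions were introduced by Korepin \cite{Kor}, and Izergin \cite{Iz} expressed the partition function as a determinant. For $\Delta<-1$ Zinn-Justin \cite{ZJ} rewrote the determinant as a discrete matrix model, whose asymptotics were established by Bleher and Liechty \cite{BL}.

In this phase a typical state has frozen corners, a disordered ring and a central droplet of $c$-vertices. This picture comes from the simulations of Sylju{\aa}sen and Zvonarev \cite{SZ} and of Allison and Reshetikhin \cite{AR}. The outer curve was predicted in \cite{CPZ}, and Bufetov \cite{Buf} has announced the full limit shape, including the boundary of the droplet.

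Allison and Reshetikhin generate states by a random walk with local flips which converges to the Gibbs measure. Coupling from the past \cite{PW} turns such a walk into an exact sampler \cite{KS}, and cluster updates have also been used \cite{KL}. None of these methods comes with a polynomial bound on the running time when $\Delta<-1$. It is already noted in \cite{AR} that a narrow neck in the graph of states separates the two possible orderings of the droplet. The resulting slowdown is reported in \cite{LKV}, and in \cite{LKRV} a run of more than 48 hours with $N=500$, $\Delta=-5$, $b=2a$ did not reproduce the predicted arctic curve. With free boundary conditions the walk is proved to be exponentially slow in a part of this phase \cite{Liu,FR}.

Polynomial algorithms are known in the disordered phase. Domino shuffling \cite{EKLP,Pr} is an exact sampler with $O(N^3)$ operations for $\Delta=0$, and a rapidly mixing chain for $a=b=c$ was found in \cite{LRS}. On general 4-regular graphs, Cai, Liu and Lu \cite{CLL} approximate the partition function in a part of the disordered phase, and show that for $c>a+b$ this is impossible in polynomial time unless $\mathrm{RP}=\mathrm{NP}$. For DW boundary conditions with $\Delta<-1$ we know of no earlier sampler, even an approximate one, with a proved polynomial running time.

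Here we construct an exact one. By an \emph{operation} we mean an arithmetic operation on rational numbers (including the integer part), a comparison, or a toss of a fair coin.

\begin{theorem}\label{main}
Let $a,b,c$ be positive rational numbers with $c\ge a+b$. There is an algorithm whose output is distributed exactly according to the Gibbs measure of the $N\times N$ 6-vertex model with DW boundary conditions, with the following cost.
\begin{enumerate}
\item The expected number of operations is $O(N^4)$, uniformly in $a,b,c$. The expected number of bit operations is polynomial in $N$ and in the bit length of $a,b,c$.
\item For fixed weights with $c>a+b$, a variant of the algorithm takes $O(N^3)$ operations in expectation.
\end{enumerate}
\end{theorem}

The proof shows that the particles of Zinn-Justin's matrix model can be coupled to the state itself. We put an integer label on every vertex and construct a correspondence of Robinson--Schensted--Knuth (RSK) type between labelled states and pairs of Gelfand--Tsetlin patterns with a common top row (Theorem \ref{rsk}).

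The construction is modelled on the description of RSK by crystal operators on the rows and columns of nonnegative matrices, see van Leeuwen \cite{vL}. It also borrows Littelmann's root operators and string coordinates \cite{Li1,Li2} and the idea of Greene's invariants \cite{Gr}. The relation between loop models and conormal varieties in \cite{KZ} suggested looking for such a structure. For sampling by means of the usual RSK correspondence see \cite{Schur}. In our matrices the entries have both signs and their parities obey the ice rule, so we prove all the properties of the operators directly. The only fact about the 6-vertex model which we quote is Izergin's formula.

\section{Labelled states and local moves}

\subsection{States}

Number the rows of the $N\times N$ grid from the top and the columns from the left. A state assigns $0$ or $1$ to every edge. The values $\ew,\en,\ee,\es$ to the West, North, East and South of each vertex must be of one of the types
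\[
a:\ \ew=\ee\ne\en=\es,\qquad
b:\ \ew=\ee=\en=\es,\qquad
c:\ \ew=\en\ne\ee=\es .
\]
The DW boundary values are $0$ on the left and top sides and $1$ on the right and bottom sides. (The edge values are the partial row and column sums of an alternating sign matrix.) The weight of a state is $a^{n_a}b^{n_b}c^{n_c}$, where $n_a,n_b,n_c$ count the vertices of each type. The Gibbs measure is proportional to the weight.

A \emph{labelled state} is a state together with an integer $m_{ij}$ at each vertex which is
\begin{center}
negative and odd for type $a$,\quad positive and odd for type $b$,\quad even for type $c$.
\end{center}
At a vertex with label $m$ we have
\begin{equation}\label{parity}
\ew+\ee\equiv\en+\es\equiv m+1 \pmod 2 .
\end{equation}
So the matrix $M=(m_{ij})$ determines the state. Let $\cM$ be the set of these matrices. Inspection of the three types shows that
\begin{equation}\label{signs}
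m\ge0\ \Rightarrow\ \ew=\en,\ \ee=\es;\qquad\quad
m\le0\ \Rightarrow\ \ew\ne\es,\ \en\ne\ee .
\end{equation}
Conversely, suppose that \eqref{parity} holds at a vertex. Then the vertex and its label are admissible as soon as $m\ge0$ and one of the two equalities in \eqref{signs} holds, or $m\le 0$ and one of the two inequalities holds.

It follows that $\cM$ is preserved by three symmetries:
\begin{itemize}
\item transposition;
\item the \emph{half-turn} $M\mapsto M^*$, which reverses the order of both rows and columns (all edge values are complemented);
\item the \emph{reflection}, which reverses the order of the rows and changes the sign of all labels (vertical edge values are complemented).
\end{itemize}

We write $x^+=\max(x,0)$, $x^-=\max(-x,0)$ and
\[
\wt_i(M)=\tfrac12\sum_j m_{ij},\qquad
\widetilde\wt_j(M)=\tfrac12\sum_i m_{ij},\qquad
|M|=\sum_{i,j}|m_{ij}| .
\]
Every row and every column has an odd number of even labels. Hence $\wt_i$ and $\widetilde\wt_j$ lie in $\Z+\frac{N-1}2$.

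\subsection{Weights}

Let $\gamma,\alpha_i,\beta_j$ be real numbers with $|\alpha_i+\beta_j|<\gamma$, and give the vertex $(i,j)$ the weights
\begin{equation}\label{inhom}
a_{ij}=\sinh(\gamma-\alpha_i-\beta_j),\quad
b_{ij}=\sinh(\gamma+\alpha_i+\beta_j),\quad
c=\sinh2\gamma .
\end{equation}
Izergin's formula \cite{Iz} for the partition function reads
\begin{equation}\label{izergin}
Z=\frac{\prod_{i,j}a_{ij}b_{ij}}{\prod_{i<k}\sinh(\alpha_i-\alpha_k)\sinh(\beta_i-\beta_k)}\,
\det\Big[\frac{c}{a_{ij}b_{ij}}\Big]_{i,j=1}^N .
\end{equation}

Give a label $m$ at $(i,j)$ the weight $e^{(\alpha_i+\beta_j)m-\gamma|m|}$. The sums of this weight over negative odd, positive odd and even $m$ are, respectively,
\begin{equation}\label{sums}
\frac{a_{ij}}{2a_{ij}b_{ij}},\qquad \frac{b_{ij}}{2a_{ij}b_{ij}},\qquad \frac{c}{2a_{ij}b_{ij}} .
\end{equation}
Therefore, if $M\in\cM$ is chosen with probability proportional to
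\begin{equation}\label{W}
W(M)=\exp\Big(-\gamma|M|+2\sum_i\alpha_i\wt_i(M)+2\sum_j\beta_j\widetilde\wt_j(M)\Big),
\end{equation}
then its underlying state has the Gibbs distribution with weights \eqref{inhom}. Moreover, $\sum_MW(M)=Z/\prod_{i,j}2a_{ij}b_{ij}$.

\subsection{Local moves}\label{moves}

Fix $M\in\cM$ and $1\le i<N$. Denote the rows $i$ and $i+1$ by $x$ and $y$, and put $d_j=\sum_{k\le j}(x_k-y_k)$. Define $\pi_0=1$ and
\begin{equation}\label{peak}
\pi_j=d_{j-1}+x_j^++y_j^-=d_j+x_j^-+y_j^+,\qquad 1\le j\le N .
\end{equation}
Note that $d_j\le\pi_j$ for all $j\ge 0$.

\begin{lemma}\label{odd}
All $\pi_j$ are odd.
\end{lemma}

\begin{proof}
Let $v$ be the value of the vertical edge between the two rows in column $j$. By \eqref{parity}, the sum of the first $k$ labels of a row is congruent modulo $2$ to $k$ plus the value of the horizontal edge following them. Now $\pi_j=X-Y$, where
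\[
X=\sum_{k<j}x_k+x_j^+,\qquad Y=\sum_{k<j}y_k-y_j^- .
\]
If $x_j\ge0$, then $X$ is the sum of $j$ labels, and by \eqref{signs} the following edge has value $v$. If $x_j<0$, it is the sum of $j-1$ labels and the following edge has value $1-v$. In both cases $X\equiv j+v$. Similarly, $Y$ is the sum of $j-1$ labels followed by the value $v$ if $y_j\ge 0$, and of $j$ labels followed by $1-v$ otherwise. So $Y\equiv j+v+1$.
\end{proof}

We call the integers $P_j=(\pi_j-1)/2$ the \emph{peaks of level $i$}, and put
\[
\ph_i(M)=\max_{0\le j\le N}P_j,\qquad \eps_i(M)=\ph_i(M)-\wt_i(M)+\wt_{i+1}(M).
\]
Since $P_1\ge0=P_0$, the maximum is attained at some $j\ge1$. The half-turn takes level $i$ to level $N-i$, reverses the order of $\pi_1,\dots,\pi_N$ and subtracts $d_N$ from them. Hence $\eps_i(M)=\ph_{N-i}(M^*)$. In particular both $\ph_i$ and $\eps_i$ are nonnegative integers.

Suppose that $\ph_i(M)>0$, and let $j$ be the \emph{first} index with $P_j=\ph_i(M)$. Then $j\ge1$ and $x_j^++y_j^-=\pi_j-d_{j-1}\ge\pi_j-\pi_{j-1}\ge2$. So exactly one of the following cases occurs, and we define the \emph{lowering move} $f_i$ accordingly.
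\begin{itemize}
\item[(A)] $x_j\ge2$ and $y_j\ge0$. Subtract $2$ from $x_j$ and add $2$ to $y_j$.
\item[(B)] $x_j\le0$ and $y_j\le-2$. Subtract $2$ from $x_j$ and add $2$ to $y_j$.
\item[(C)] $x_j\ge1$ and $y_j\le-1$. Subtract $1$ from $x_j$ and $x_{j+1}$, and add $1$ to $y_j$ and $y_{j+1}$.
\end{itemize}
In case (C) the number $d_j=\pi_j$ is odd while $d_N$ is even, so $j<N$. Also, $\pi_{j+1}\le\pi_j=d_j$ forces
\begin{equation}\label{next}
x_{j+1}\le0\le y_{j+1},\qquad P_{j+1}=P_j .
\end{equation}
Let $j'$ be the last column changed by the move: $j'=j$ in (A) and (B), and $j'=j+1$ in (C).

The \emph{raising move} is $e_iM=(f_{N-i}M^*)^*$. It is defined when $\eps_i(M)>0$, and it acts at the \emph{last} maximal peak.

\begin{lemma}\label{move}
The matrix $f_iM$ belongs to $\cM$. The move preserves $|M|$ and $\widetilde\wt$, and transfers one unit from $\wt_i$ to $\wt_{i+1}$. It changes the peaks as follows.
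\begin{enumerate}
\item On level $i$, the peak with index $t$ is unchanged for $t<j$, falls by $1$ for $j\le t\le j'$, and falls by $2$ for $t>j'$.
\item On level $i+1$, it rises by $1$ for $t>j$, and also for $t=j$ in case (A).
\item On level $i-1$, it rises by $1$ for $t>j$, and also for $t=j$ in case (B).
\end{enumerate}
All other peaks are unchanged. Moreover, $e_if_iM=M$.
\end{lemma}

\begin{proof}
Each label which is changed is either nonnegative both before and after the move, or nonpositive both before and after it. In cases (A) and (B) the edge values do not change, so the result is in $\cM$.

In case (C) we complement the four edges around the face between the four vertices. This preserves \eqref{parity}. The labels $x_j$ and $y_{j+1}$ stay nonnegative, and their outer edges are unchanged, so they still satisfy $\ew=\en$ and $\ee=\es$ respectively. The labels $y_j$ and $x_{j+1}$ stay nonpositive, and still satisfy $\ew\ne\es$ and $\en\ne\ee$ respectively. Thus $f_iM\in\cM$.

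Because no label passes through zero, the changes of all the quantities $m^\pm$ are known. Substituting them into $|M|$ and \eqref{peak} gives the assertions about $|M|$, the weights and the peaks.

By item 1 and \eqref{next}, the last maximal peak of level $i$ in $f_iM$ has index $j'$. In that column the new labels satisfy $y_{j'}\ge2$, $x_{j'}\ge0$ in case (A); $y_{j'}\le0$, $x_{j'}\le-2$ in case (B); and $y_{j'}\ge1$, $x_{j'}\le-1$ in case (C). These are the half-turn images of the conditions (A), (B), (C), so $e_i$ undoes the move.
\end{proof}

By the half-turn, also $f_ie_iM=M$ whenever $\eps_i(M)>0$. Lemma \ref{move} implies the following rules.
\begin{equation}\label{rules}
\begin{array}{l}
f_i\text{ lowers }\ph_i\text{ by }1\text{ and raises }\eps_i\text{ by }1;\\
f_i\text{ lowers }\eps_{i\pm1}\text{ by }0\text{ or }1,\text{ so }e_i\text{ raises }\eps_{i\pm1}\text{ by }0\text{ or }1;\\
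f_i\text{ and }e_i\text{ do not change }\eps_k\text{ if }|k-i|\ge2 .
\end{array}
\end{equation}
Transposition gives moves $\tilde f_k,\tilde e_k$ and numbers $\tilde\ph_k,\tilde\eps_k$ for the columns.

On the underlying state, move (C) is one of the flips of \cite{AR}. The labels decide where it takes place.

\section{The correspondence}

\subsection{General strategy}

Let $l_1>\dots>l_N$ be integers. We always associate with them the weakly decreasing sequence
\[
\lambda_i=l_i+i-\tfrac{N+1}2\in\Z+\tfrac{N-1}2 .
\]
A \emph{Gelfand--Tsetlin pattern} $T$ with top row $\lambda$ is a sequence $\lambda^{(N)}=\lambda$, $\lambda^{(N-1)},\dots,\lambda^{(1)}$, where $\lambda^{(n)}\in(\Z+\frac{N-1}2)^n$ and consecutive rows interlace:
\[
\lambda^{(n)}_i\ge\lambda^{(n-1)}_i\ge\lambda^{(n)}_{i+1}.
\]
Put $\wt_n(T)=\sum_i\lambda^{(n)}_i-\sum_i\lambda^{(n-1)}_i$. The classical formulas for Schur functions \cite[Chapter 7]{St} give
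\begin{equation}\label{schur}
\chi_\lambda(\alpha):=\sum_Te^{2\sum_n\alpha_n\wt_n(T)}
=\frac{\det[e^{2\alpha_il_k}]}{\prod_{i<k}2\sinh(\alpha_i-\alpha_k)},\qquad
\chi_\lambda(0)=\prod_{i<k}\frac{l_i-l_k}{k-i}.
\end{equation}

\begin{theorem}\label{rsk}
There is a bijection $\Phi$ from the triples $(l,T,\widetilde T)$, where $T$ and $\widetilde T$ are patterns with top row $\lambda$, onto $\cM$, such that $M=\Phi(l,T,\widetilde T)$ satisfies
\[
\wt(M)=\wt(T),\qquad\widetilde\wt(M)=\wt(\widetilde T),\qquad |M|=2\sum_i|l_i| .
\]
It can be computed in $O(N^3)$ operations on integers.
\end{theorem}

Call $M$ \emph{highest} if all $\eps_i(M)$ and all $\tilde\eps_k(M)$ vanish. We will show that every labelled state is reached from a unique highest state by lowering moves prescribed by two patterns. Then we will find the highest states.

\subsection{Moves on adjacent levels}

\begin{lemma}\label{greene}
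For each ordered pair $(i,k)$ with $|i-k|=1$ there is a function $G_{ik}$ on $\cM$ such that
\begin{gather}
\ph_i\le G_{ik},\qquad\max(G_{ik},G_{ki})=\ph_i+\ph_k,\label{G1}\\
G_{ik}(f_iM)\le G_{ik}(M)-1,\qquad G_{ik}(f_kM)\le G_{ik}(M),\label{G2}
\end{gather}
whenever the moves are defined.
\end{lemma}

\begin{proof}
Let $Q_u$ and $P_t$ be the peaks of levels $i-1$ and $i$. Let $z$ be row $i$, which these levels share. Define
\begin{align*}
G_{i,i-1}&=\max_{0\le u\le t,\ t\ge1}g(u,t),\qquad g(u,t)=Q_u+P_t-\mathbf 1_{u=t}\,z_t^-,\\
G_{i-1,i}&=\max_{0\le t\le u,\ u\ge1}\big(Q_u+P_t-\mathbf 1_{u=t}\,z_t^+\big).
\end{align*}
Taking $u=0$, respectively $t=0$, gives the first part of \eqref{G1}. The second part holds because one of $z_t^\pm$ vanishes.

The reflection replaces two adjacent rows $(x,y)$ by $(-y,-x)$. This preserves their peaks and commutes with the lowering move, exchanging the cases (A) and (B). It interchanges the two definitions above. So it is enough to prove \eqref{G2} for $G=G_{i,i-1}$. We use Lemma \ref{move} throughout.

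\emph{The move $f_i$, acting in columns $j,\dots,j'$.} We show that every new value of $g(u,t)$ is at most $G(M)-1$.
\begin{itemize}
\item If $t<j$, then $g(u,t)$ is unchanged. Since $P_t\le P_j-1$, it is at most the old value of $g(u,j)-1$.
\item If $t>j'$, then $P_t$ falls by $2$, $Q_u$ rises by at most $1$, and $z_t$ is unchanged.
\item If $j\le t\le j'$, then $P_t$ falls by $1$ and $z_t^-$ does not fall. The peak $Q_u$ rises only if $u=t=j$ in case (B) or $u=t=j+1$ in case (C). In both situations $z_t^-$ rises by at least $1$, which compensates for this.
\end{itemize}

\emph{The move $f_{i-1}$, acting in columns $j,\dots,j'$.} We show that every new value of $g(u,t)$ is at most $G(M)$.
\begin{itemize}
\item If $u<j$, then $Q_u$ and the term $\mathbf 1_{u=t}z_t^-$ are unchanged. So $g(u,t)$ changes only if $P_t$ rises, and then either $t>j$, or $t=j$ and $z_j\ge0$. In terms of the old peaks the new value is $Q_u+P_t+1\le Q_j+P_t=g(j,t)$.
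\item If $u\ge j$, then $Q_u$ falls by at least $1$ and $P_t$ rises by at most $1$. So $g(u,t)$ can rise only if $u=t$ and $z_t^-$ falls. This requires $u=t=j$ and case (B) or (C), and then $P_j$ is unchanged. In case (C) both $Q_j$ and $z_j^-$ fall by $1$, and $g(j,j)$ is unchanged. In case (B) let primes denote the new values. The label above $z_j$ is nonpositive, so \eqref{peak} and $d_{j-1}\le\pi_{j-1}$ give $Q_j'\le Q_{j-1}+\frac12(z_j')^-$. Hence $g'(j,j)\le Q_{j-1}+P_j=g(j-1,j)$.\qedhere
\end{itemize}
\end{proof}

\begin{lemma}\label{ranktwo}
Let $|i-k|=1$. The following hold whenever the moves in them are defined.
\begin{enumerate}
\item If $\eps_k(M)=0$, then $\eps_i\big(e_k^{\,r}e_i^{\,\eps_i(M)}M\big)=0$ for every $r\ge 0$.
\item If $\eps_i(M)=\eps_k(M)=0$ and $0\le r\le s$, then $\eps_k(f_i^sf_k^rM)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the half-turn, the first claim is equivalent to the same claim with $\ph,f$ in place of $\eps,e$. If $\ph_k(M)=0$, then $G_{ik}(M)=\ph_i(M)$ by \eqref{G1}. By \eqref{G2}, $G_{ik}\le0$ after $\ph_i(M)$ moves $f_i$, and this persists under $f_k$. It remains to use $0\le\ph_i\le G_{ik}$.

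For the second claim let $L=\ph_i(M)+\ph_k(M)$. At $f_i^sf_k^rM$ we have $G_{ik}\le L-s$ and $G_{ki}\le L-r$, so $\ph_i+\ph_k\le L-r$. The quantity $\ph_i+\ph_k-\eps_i-\eps_k$ is the difference of the weights of the top and bottom rows among the three rows involved. It equals $L$ at $M$, and it falls by $1$ under each move. Therefore $\eps_i+\eps_k\le s$ at $f_i^sf_k^rM$. But $\eps_i\ge s$ there by \eqref{rules}.
\end{proof}

\subsection{Rows and columns}

\begin{lemma}\label{rowcol}
The row moves preserve all $\tilde\eps_k$, and the column moves preserve all $\eps_i$.
\end{lemma}

\begin{proof}
We first show that $f_i$ does not increase $\tilde\ph_k$. Let $\tilde\pi_t$ be the numbers \eqref{peak} for the columns $k$ and $k+1$. The move preserves the sums $x_t+y_t$, so only $\tilde\pi_i$ and $\tilde\pi_{i+1}$ can change. With constants $C,C'$ not affected by the move,
\begin{gather*}
\tilde\pi_i=C+x_k^++x_{k+1}^-,\qquad\tilde\pi_{i+1}=C'+y_k^-+y_{k+1}^+,\\
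\tilde\pi_{i+1}-\tilde\pi_i=y_k^++y_{k+1}^--x_k^--x_{k+1}^+ .
\end{gather*}
If $k=j'$, then $x_k$ decreases and $y_k$ increases, so neither number rises. In case (C) with $k=j$ or $k=j-1$, both numbers are unchanged.

There remain the cases (A) and (B) with $k=j-1$. Since $j$ is the first maximal peak,
\[
2\le\pi_j-\pi_{j-1}=x_j^++y_j^--x_k^--y_k^+ .
\]
In case (A) we have $y_j^-=0$, so before the move $\tilde\pi_i-\tilde\pi_{i+1}\ge2$. The move adds $2$ to $\tilde\pi_{i+1}$ and does not change $\tilde\pi_i$. In case (B) we have $x_j^+=0$, so $\tilde\pi_{i+1}-\tilde\pi_i\ge2$. The move adds $2$ to $\tilde\pi_i$ and does not change $\tilde\pi_{i+1}$. In both cases the maximum is unchanged.

Row moves preserve $\widetilde\wt$, so $f_i$ increases neither $\tilde\ph_k$ nor $\tilde\eps_k$. By the half-turn the same is true for $e_i$. These moves are mutually inverse, so they preserve $\tilde\eps_k$. Transposition gives the other statement.
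\end{proof}

\subsection{Moves prescribed by a pattern}\label{patterns}

Let $\cH_n$ be the set of $M\in\cM$ with $\eps_1=\dots=\eps_{n-1}=0$. In particular $\cH_1=\cM$. For $M\in\cH_n$ the sequence $\nu=(\wt_1(M),\dots,\wt_n(M))$ is weakly decreasing, since $\nu_i-\nu_{i+1}=\ph_i(M)$. For a row $\mu$ of length $n-1$ interlacing with $\nu$, put
\begin{equation}\label{D}
D_\mu M=f_{n-1}^{r_{n-1}}\cdots f_2^{r_2}f_1^{r_1}M,\qquad r_i=\sum_{k\le i}(\nu_k-\mu_k).
\end{equation}

\begin{lemma}\label{branch}
For $2\le n\le N$, the map $(M,\mu)\mapsto D_\mu M$ is well defined and is a bijection onto $\cH_{n-1}$. The first $n-1$ row weights of $D_\mu M$ form the row $\mu$.
\end{lemma}

\begin{proof}
Put $r_0=0$. The interlacing inequalities are equivalent to
\begin{equation}\label{string}
r_{i-1}\le r_i\le r_{i-1}+\nu_i-\nu_{i+1},\qquad 1\le i<n .
\end{equation}
Let $M_0=M$ and $M_i=f_i^{r_i}M_{i-1}$. By \eqref{rules}, $\eps_k(M_{i-1})=0$ for $i\le k<n$. Hence
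\begin{equation}\label{room}
\ph_i(M_{i-1})=\nu_i+r_{i-1}-\nu_{i+1}\ge r_i .
\end{equation}
So $M_i$ is defined, and $\eps_i(M_i)=r_i$. For $i\ge2$, Lemma \ref{ranktwo}(2) applied to $M_{i-2}$ gives $\eps_{i-1}(M_i)=0$, and the later moves do not affect this. Thus $M_{n-1}\in\cH_{n-1}$, and its $i$-th row weight is $\nu_i+r_{i-1}-r_i=\mu_i$. The map is injective, because $M$ and the $r_i$ are recovered from $M_{n-1}$ by
\begin{equation}\label{raise}
r_i=\eps_i(M_i),\qquad M_{i-1}=e_i^{r_i}M_i,\qquad i=n-1,\dots,1 .
\end{equation}

Now apply \eqref{raise} to an arbitrary $M_{n-1}\in\cH_{n-1}$. We claim that $\eps_k(M_i)=0$ for all $1\le k<n$ with $k\ne i$. This is true for $i=n-1$. In passing from $M_i$ to $M_{i-1}$, the number $\eps_i$ becomes zero, and the $\eps_k$ with $|k-i|\ge2$ do not change. If $i+1<n$, then $\eps_{i+1}(M_{i-1})=0$ by Lemma \ref{ranktwo}(1) applied to $M_{i+1}$. The claim follows by descending induction, and so $M_0\in\cH_n$.

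Let $\nu$ consist of the first $n$ row weights of $M_0$. The right inequality in \eqref{string} holds because $f_i$ can be applied $r_i$ times to $M_{i-1}$, see \eqref{room}. The left one holds because $\eps_{i-1}(M_i)=0$ and each move $e_i$ raises $\eps_{i-1}$ by at most $1$. So $M_{n-1}=D_\mu M_0$ for an interlacing row $\mu$.
\end{proof}

For $M\in\cH_N$ and a pattern $T$ with top row $\wt(M)$, put
\[
D_TM=D_{\lambda^{(1)}}\cdots D_{\lambda^{(N-1)}}M .
\]
By Lemma \ref{branch}, $(M,T)\mapsto D_TM$ is a bijection onto $\cM$, and $\wt(D_TM)=\wt(T)$. Define $\widetilde D_{\widetilde T}$ in the same way with column moves. By Lemma \ref{rowcol}, column moves preserve $\cH_N$ and its complement, and they do not change $\wt$. Consequently every $M\in\cM$ has a unique representation
\begin{equation}\label{decomp}
M=D_T\widetilde D_{\widetilde T}B,
\end{equation}
where $B$ is highest, $T$ has top row $\wt(B)$, and $\widetilde T$ has top row $\widetilde\wt(B)$. Here $\wt(M)=\wt(T)$, $\widetilde\wt(M)=\wt(\widetilde T)$ and $|M|=|B|$.

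\subsection{The highest states}\label{highest}

\begin{lemma}\label{unique}
For each $l$ there is exactly one highest state $B_l$ with $\wt(B_l)=\lambda$. It satisfies $\widetilde\wt(B_l)=\lambda$ and $|B_l|=2\sum_i|l_i|$.
\end{lemma}

\begin{proof}
By \eqref{W} and \eqref{decomp},
\[
\sum_MW(M)=\sum_{B\text{ highest}}e^{-\gamma|B|}\chi_{\wt(B)}(\alpha)\chi_{\widetilde\wt(B)}(\beta).
\]
On the other hand, $c/2a_{ij}b_{ij}=\sum_{k\in\Z}e^{2k(\alpha_i+\beta_j)-2\gamma|k|}$ by \eqref{sums}. So \eqref{izergin}, the Cauchy--Binet formula and \eqref{schur} give
\begin{align*}
\sum_MW(M)&=\frac{\det[c/2a_{ij}b_{ij}]}{\prod_{i<k}2\sinh(\alpha_i-\alpha_k)\cdot2\sinh(\beta_i-\beta_k)}\\
&=\sum_{l_1>\dots>l_N}e^{-2\gamma\sum_i|l_i|}\chi_\lambda(\alpha)\chi_\lambda(\beta).
\end{align*}
Both expansions converge absolutely on an open set of parameters, so we can compare the coefficients of each power of $e^{-\gamma}$. These are finite sums, and the products $\chi_\lambda(\alpha)\chi_{\lambda'}(\beta)$ are linearly independent.
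\end{proof}

To compute $B_l$ it is enough to write down any $S\in\cH_N$ with $\wt(S)=\lambda$. Indeed, apply the column version of \eqref{raise} to $S$ for $n=2,\dots,N$. By Lemmas \ref{rowcol} and \ref{branch} the result is a highest state with row weight $\lambda$, so it is $B_l$.

Put
\[
K=\min\big(N,\,1+\#\{i:l_i>0\}\big),\qquad n_i=l_i+i-K .
\]
Then $n_1\ge\dots\ge n_N$, with $n_i\ge0$ for $i<K$ and $n_i\le0$ for $i>K$. Let $O$ be the matrix
\[
O_{ij}=\begin{cases}
\phantom{-}1,& i+j\le K\ \text{ or }\ i+j\ge2N+2-K,\\
-1,&|i-j|\ge K,\\
\phantom{-}0,&\text{otherwise}.
\end{cases}
\]
Let $S_l$ be obtained from $O$ by replacing the leftmost zero of each row $i$, which is in column $|i-K|+1$, by $2n_i$.

\begin{lemma}\label{seed}
$S_l\in\cH_N$ and $\wt(S_l)=\lambda$.
\end{lemma}

\begin{proof}
The zeros in row $i$ of $O$ form a nonempty interval whose ends are congruent to $i+K+1$ modulo $2$. The same holds for columns. Define the edge values by \eqref{parity}, starting with $0$ on the left and top sides. Then the right and bottom boundary values are $1$, and $\ew=\en$ at each zero. In the two corners filled with $1$ we have $\ew=\en$, and in the two corners filled with $-1$ we have $\ew\ne\en$. Hence $O\in\cM$. Even labels are unrestricted, so also $S_l\in\cM$.

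Rows $i$ and $i+1$ of $O$ differ in exactly two columns. In the left one they are $(1,0)$ or $(0,-1)$, and in the right one $(-1,0)$ or $(0,1)$. Between these columns both rows vanish, and outside them both equal $1$ or both equal $-1$. So all $\pi_j=1$, all peaks of $O$ vanish, and every row has the same sum $2K-N-1$ as the first. This gives $\wt_i(S_l)=K-\frac{N+1}2+n_i=\lambda_i$.

On level $i$ the replacement affects two consecutive columns. The peaks to their left remain zero. The peak in the first of them becomes $n_{i+1}^-$ if $i<K$, and $n_i^+$ if $i\ge K$. All later peaks become $n_i-n_{i+1}$. By the sign conditions on the $n_i$ the last number is the largest, so $\eps_i(S_l)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rsk}]
Put $\Phi(l,T,\widetilde T)=D_T\widetilde D_{\widetilde T}B_l$. By \eqref{decomp} and Lemma \ref{unique} this is a bijection with the required properties. Starting from $S_l$, it is computed by applying $3\binom N2$ powers of moves. Each power takes $O(N)$ operations, whatever the exponent, by Appendix \ref{sweep}.
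\end{proof}

\section{Random states in the antiferroelectric phase}

In this section we prove Theorem \ref{main}.

\subsection{The distribution of the patterns}\label{law}

Let $0<p,q<1$, and put
\[
\omega(x)=p^{2x^+}q^{2x^-},\qquad x\in\Z .
\]
Choose $l_1>\dots>l_N$ with probability proportional to
\begin{equation}\label{gas}
\prod_{i<k}(l_i-l_k)^2\prod_i\omega(l_i).
\end{equation}
Then choose $T$ and $\widetilde T$ independently and uniformly among the patterns with top row $\lambda$. By \eqref{schur}, the probability of a triple is proportional to $\prod_i\omega(l_i)$.

For $M=\Phi(l,T,\widetilde T)$ we have $\sum|m_{ij}|=2\sum|l_i|$ and $\sum m_{ij}=2\sum l_i$, hence $\sum m_{ij}^\pm=2\sum l_i^\pm$. So the probability of $M$ is proportional to $\prod_{i,j}p^{m_{ij}^+}q^{m_{ij}^-}$. Summing over the labels, we see that \emph{the underlying state of $M$ has the Gibbs distribution with weights}
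\begin{equation}\label{primed}
\begin{gathered}
a'=\frac q{1-q^2},\qquad b'=\frac p{1-p^2},\\
c'=1+\frac{p^2}{1-p^2}+\frac{q^2}{1-q^2}=\sqrt{a'^2+\tfrac14}+\sqrt{b'^2+\tfrac14}\,.
\end{gathered}
\end{equation}

\subsection{The choice of parameters}\label{param}

We need rational $p,q$, and we need to include the boundary $c=a+b$. Both are achieved by a rejection step. Normalize the weights so that $c=1$, and let $\delta=N^{-2}$.

The function $h(\kappa)=\sqrt{a^2+\kappa^2/4}+\sqrt{b^2+\kappa^2/4}$ is increasing and $1$-Lipschitz for $\kappa\ge 0$, with $h(0)\le1<h(1)$. Let $\kappa$ be the least positive multiple of $\delta$ with $h(\kappa)\ge1$. This condition is tested by squaring. Then $\delta\le\kappa\le1$ and $1\le h(\kappa)\le1+\delta$.

If $p=y/(1+y)$, then $b'=\psi(y)$, where $\psi(y)=y(1+y)/(1+2y)$. The function $\psi$ is increasing and $1$-Lipschitz, and $y/2\le\psi(y)\le y$. Take the least $y$ of the form $(1+k\delta)b/\kappa$, $1\le k\le N^2$, with $\psi(y)\ge b/\kappa$. Then $b\le\kappa b'\le(1+\delta)b$. Choose $q$ from $a$ in the same way. By \eqref{primed}, $h(\kappa)\le\kappa c'\le(1+\delta)h(\kappa)$. Thus, in $O(N^2)$ operations, we have found rational $p,q,\kappa$ with
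\begin{equation}\label{close}
1\le\frac{\kappa a'}a,\ \frac{\kappa b'}b,\ \frac{\kappa c'}c\le(1+\delta)^2,\qquad
\max(p,q)\le1-\frac1{1+2N^2}.
\end{equation}

Draw a state with the weights $a',b',c'$ and accept it with probability
\begin{equation}\label{accept}
\Big(\frac a{\kappa a'}\Big)^{n_a}\Big(\frac b{\kappa b'}\Big)^{n_b}\Big(\frac c{\kappa c'}\Big)^{n_c}\ge(1+\delta)^{-2N^2}\ge e^{-2}.
\end{equation}
Otherwise start again. Since $n_a+n_b+n_c=N^2$, the accepted state has exactly the Gibbs distribution with weights $a,b,c$. The expected number of rounds is at most $e^2$, so it is enough to bound the expected cost of one round.

Let $L=2+\max_i|l_i|\le2+|M|/2$. Given the state, the labels are independent, and by \eqref{close} they have geometric tails on the scale $N^2$. Therefore, uniformly in the weights,
\begin{equation}\label{moments}
\mathbb E\,L^k=O_k(N^{4k}),\qquad\mathbb E\log^2L=O\big(\log^2(N+1)\big).
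\end{equation}

\subsection{Drawing the top row and the patterns}\label{draw}

A coin with a rational bias is simulated with $O(1)$ expected operations, by comparing fair bits with the binary digits of the bias. Suppose that we can evaluate the distribution function of an integer random variable $x$. Then we can draw $x$ exactly by a sequence of biased coins: first its sign, then its dyadic block, and then its position in the block by bisection. This takes $O(\log(2+|x|))$ evaluations, all at points of size $O(2+|x|)$.

\subsubsection{The top row}

The measure \eqref{gas} is an orthogonal polynomial ensemble. We use the standard sequential algorithm for determinantal projection processes \cite{HKPV}, which in this case reads as follows. Put
\[
\xi(x)=(1,x,\dots,x^{N-1})^{\mathsf T},\qquad
A_0=\Big(\sum_{x\in\Z}\omega(x)\xi(x)\xi(x)^{\mathsf T}\Big)^{-1}.
\]
For $k=0,\dots,N-1$, draw $x$ with probability $\omega(x)\,\xi(x)^{\mathsf T}A_k\xi(x)/(N-k)$, and set
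\[
A_{k+1}=A_k-\frac{A_k\xi(x)\xi(x)^{\mathsf T}A_k}{\xi(x)^{\mathsf T}A_k\xi(x)} .
\]
The $N$ points, sorted, have the distribution \eqref{gas}.

All sums needed here are explicit. For a polynomial $R$ of degree $O(N)$ and $0<\theta<1$, solve the triangular system $F(x)-\theta F(x+1)=R(x)$ for a polynomial $F$, in $O(N^2)$ operations. Then $\sum_{x\ge n}\theta^xR(x)=\theta^nF(n)$. We use this with $\theta=p^2$ and $\theta=q^2$ on the two half-lines. Computing $A_0$ takes $O(N^3)$ operations. Each step takes $O(N^2)$ operations, and $O(\log L)$ evaluations of cost $O(N+\log L)$. By \eqref{moments} the expected total is $O(N^3)$.

\subsubsection{The patterns}

We draw the rows of a pattern from the top down. Suppose that $\lambda^{(n)}$ is known, and put $x_i=\lambda^{(n-1)}_i-i+\frac{N+1}2$. Interlacing says that the $x_i$ lie in given disjoint integer intervals $I_1,\dots,I_{n-1}$. By \eqref{schur} their distribution is proportional to $\prod_{i<k}(x_i-x_k)$. Up to a fixed sign, this is the determinant with columns $\eta(x_i)$, where $\eta(x)=(1,x,\dots,x^{n-2})^{\mathsf T}$.

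Let $\sigma_i=\sum_{x\in I_i}\eta(x)$, and let $V_i$ be the matrix with columns
\[
\eta(x_1),\dots,\eta(x_{i-1}),\sigma_i,\dots,\sigma_{n-1}.
\]
By multilinearity, $\det V_i$ is proportional to the probability of the values $x_1,\dots,x_{i-1}$, so it is nonzero. By Cramer's rule, the conditional probability of $x_i=x\in I_i$ is the $i$-th coordinate of $V_i^{-1}\eta(x)$. This is a polynomial in $x$, and so is its partial sum.

The vectors $\sigma_i$ and the matrix $V_1^{-1}$ take $O(n^3)$ operations. Each $x_i$ takes $O(n^2+n\log L)$ operations, including the rank one update from $V_i^{-1}$ to $V_{i+1}^{-1}$. So a pattern takes $O(N^4+N^3\log L)$ operations.

\subsection{The running time}

\subsubsection{Arbitrary weights with $c\ge a+b$}

By Section \ref{draw}, \eqref{moments} and Theorem \ref{rsk}, one round takes $O(N^4)$ operations in expectation.

We keep all fractions in lowest terms. The entries of $A_k$ and $V_i^{-1}$, and the solutions of the triangular systems, are ratios of determinants of order $O(N)$. The entries of these determinants, the powers of $p$ and $q$, and the integers used in $\Phi$ have bit length polynomial in $N$, $L$ and the bit length of $a,b,c$. The same is therefore true of all numbers in the computation. By \eqref{moments} the expected number of bit operations is polynomial. This proves the first part of Theorem \ref{main}.

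\subsubsection{Fixed weights with $c>a+b$}

Only the patterns took more than $O(N^3)$ operations. We now draw them by Krattenthaler's algorithm \cite{Kr}, which produces a uniformly random semistandard tableau of a given shape with entries at most $N$. It fills the cells with independent uniform integers, and then performs for each cell one modified jeu de taquin slide, whose steps go right or down.

Patterns with top row $\lambda$ are equivalent to such tableaux of shape $(\lambda_i-\lambda_N)_i$. This shape has at most $N$ rows and $2L$ columns, so the cost is $O(NL(N+L))$. It remains to show that $\mathbb E L^2=O(N^2)$.

Since $h(0)<1$, the number $\kappa$ is bounded below independently of $N$. So $p$ and $q$ stay in a compact subset of $(0,1)$. Below, $C$ denotes constants depending only on the weights. The probability that a site $x$ is occupied by one of the $l_i$ is
\[
\omega(x)\,\xi(x)^{\mathsf T}A_0\xi(x)=\omega(x)\max_{\deg R<N}\frac{R(x)^2}{\sum_y\omega(y)R(y)^2}.
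\]
Lagrange interpolation at the points $0,\dots,N-1$ gives
\[
|R(x)|\le\frac{2^{N-1}(|x|+N)^{N-1}}{(N-1)!}\max_{0\le y<N}|R(y)| ,
\]
and $\omega(y)\ge p^{2N}$ at these points. Hence the probability is at most
\[
C^N(1+|x|/N)^{2N}\max(p,q)^{2|x|}.
\]
This is at most $\max(p,q)^{|x|}$ when $|x|$ exceeds a sufficiently large multiple of $N$. Summing over $x$ gives $\mathbb EL^2=O(N^2)$. This completes the proof of Theorem \ref{main}.\qed

\section{Conclusion}

We have shown that for all $\Delta\le-1$ a state of the 6-vertex model with DW boundary conditions can be drawn exactly in polynomial time. Different runs give independent states. The narrow neck between the two orderings of the droplet plays no role, because no Markov chain has to cross it.

The bijection $\Phi$ does not depend on the weights. By \eqref{W}, it also represents the inhomogeneous Gibbs measure \eqref{inhom} as the image of the measure on triples with weight
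\[
\exp\Big(-2\gamma\sum_i|l_i|+2\sum_i\alpha_i\wt_i(T)+2\sum_j\beta_j\wt_j(\widetilde T)\Big).
\]

The method does not cover the disordered phase, where the expansion \eqref{sums} into positive terms is not available, and it relies on DW boundary conditions. We have not derived new information about the shape of the droplet. It would be interesting to read its boundary directly from the two patterns.

\appendix

\section{Implementation}

\subsection{Main loop}

\begin{enumerate}
\item Find $\kappa,p,q$ as in Section \ref{param}.
\item Draw $l$, and then $T$ and $\widetilde T$, as in Section \ref{draw}.
\item Write down $S_l$, and raise it to $B_l$ by column moves as in Section \ref{highest}.
\item Compute $M=D_T\widetilde D_{\widetilde T}B_l$ using \eqref{D}.
\item Declare a vertex to be of type $a$, $b$ or $c$ according as its label is negative odd, positive odd or even.
\item Output this state with probability \eqref{accept}. Otherwise return to step 2.
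\end{enumerate}

For example, for $N=2$ and $l=(1,-1)$,
\[
S_l=\begin{pmatrix}1&0\\-2&1\end{pmatrix},\qquad
B_l=\begin{pmatrix}2&-1\\-1&0\end{pmatrix}.
\]
There are two patterns with top row $(\frac12,-\frac12)$. The four pairs of patterns give $B_l$, $\tilde f_1B_l=S_l$, and
\[
f_1B_l=\begin{pmatrix}1&-2\\0&1\end{pmatrix},\qquad
f_1\tilde f_1B_l=\begin{pmatrix}0&-1\\-1&2\end{pmatrix}.
\]

\subsection{A power of a move}\label{sweep}

The following procedure computes $f_i^rM$, for $r\le\ph_i(M)$, in $O(N)$ operations. Compute the peaks of level $i$ and the numbers $g_j=(P_j-\max_{t<j}P_t)^+$. Then, for $j=N,\dots,1$:
\begin{enumerate}
\item Put $s=\min(r,g_j)$ and $s'=\min(s,x_j^+,y_j^-)$.
\item Transfer $2s-s'$ from $x_j$ to $y_j$. If $s'>0$, transfer $s'$ from $x_{j+1}$ to $y_{j+1}$.
\item Replace $r$ by $r-s$.
\end{enumerate}

To justify it, note that a move at $j$ changes neither the labels nor the peaks to the left of $j$. By Lemma \ref{move} it lowers both $P_j$ and $\ph_i$ by one. So the first maximal peak never moves to the right, and it stays at $j$ for exactly $g_j$ moves. These moves are of type (C) as long as $x_j\ge1$ and $y_j\le-1$, and of type (A) or (B) afterwards.

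Powers of $e_i$, $\tilde f_k$ and $\tilde e_k$ are computed by the same procedure, reading the two rows or columns in the order given by the half-turn and transposition.

\end{document}
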